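\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\p}{\partial}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{The Calogero-Moser partition for affine Weyl groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
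\noindent We use the trigonometric Cherednik algebra at $t=0$ to define a Calogero-Moser partition of the tempered representations of an affine Hecke algebra. For equal parameters, and in all types, we prove that it is the partition given by the two-sided cells of the affine Weyl group. This is the affine form of the conjecture of Gordon and Martino. The proof recovers nilpotent orbits, the number of left cells, Lusztig's pairs $(x,\sigma)$ and invariance under his non-abelian Fourier transform from the Calogero-Moser space.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{} Let $W$ be a finite Coxeter group. The blocks of the restricted rational Cherednik algebra of $W$ divide its irreducible representations into Calogero-Moser families. Gordon and Martino \cite{GM} conjectured that these are the families defined by two-sided Kazhdan-Lusztig cells, and Bonnaf\'e and Rouquier \cite{BR} refined the conjecture to one-sided cells. The comparison has been carried out for the groups $G(m,d,n)$ in \cite{GM,Ma,Be}, and for several exceptional groups in \cite{Ci,BT}. These results concern finite groups, and they rest on explicit descriptions of the two partitions. For a Weyl group, however, Lusztig attaches much more to a family: a nilpotent orbit, a finite group $\Gamma$, a labelling by a set $\mc{M}(\Gamma)$ of pairs $(x,\sigma)$, and a Fourier transform. One would like to find this structure in the Calogero-Moser space. The aim of this paper is to do so for affine Weyl groups, where every nilpotent orbit takes part.

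\subsection{} Let $G$ be a simply connected simple group with maximal torus $T$. The tempered representations of the affine Hecke algebra of $W\ltimes X^*(T)$ are labelled by triples $\pi=(x,e,\sigma)$, and the nilpotent element $e$ records the two-sided cell $\mathbf{c}_e$ of $\pi$. To each $\pi$ we attach a Verma module $M(\pi)$ for the trigonometric Cherednik algebra at $t=0$. Its support is a subvariety of the trigonometric Calogero-Moser space $X$, which is the phase space of a complex integrable system. We prove the following.
\begin{enumerate}
\item The points of $X$ with real values of the integrals of motion, and whose forward trajectory grows at most polynomially, form a disjoint union of varieties $X_e$, one for each nilpotent orbit. The supports of the $M(\pi)$ divide the tempered representations exactly according to two-sided cells. The degree of $X_e$ over the configuration space is the number of left cells in $\mathbf{c}_e$ (Theorem \ref{sec:main}).
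\item The multiplicities of the $M(\pi)$ along a component of $X_e$ are invariant under the non-abelian Fourier transform (Theorem \ref{sec:fourier}).
\item The cell $\mathbf{c}_e$ is finite if and only if $X_e$ contracts to a point. The simple modules at that point are then canonically labelled by the pairs $(x,\sigma)$ in the family of $\mathbf{c}_e$ (Theorem \ref{sec:blocks}).
\end{enumerate}
In types $G_2$, $F_4$ and $E_8$, statement (3) labels a block of the restricted \emph{rational} Cherednik algebra by elements of $\mc{M}(S_3)$, $\mc{M}(S_4)$ and $\mc{M}(S_5)$ (Theorem \ref{sec:rational}). The proofs of (1)--(3) do not use the classification of root systems. The key step is Theorem \ref{sec:weights}, which says that the support cycle of a Verma module depends only on its weights. We prove it by playing the attracting set of the flow against the repelling set.

\subsection{} We know of no earlier comparison of the two partitions for an infinite Coxeter group. The algebra and its centre are studied in \cite{Ob,EOS}, and the simple modules for $t\neq0$ in \cite{Va}. Multiplicities along components of supports were introduced, for finite groups, in \cite{BR}. The nearest relative of (2) is Michel's theorem \cite{Mi}, building on \cite{CD}, that the truncated Fourier transform of a finite group preserves Jucys-Murphy spectra. The relation between bound states and discrete series, in a quantum system, is due to Heckman and Opdam \cite{HO}. We also borrow Kato's duality \cite{Ka}, and the argument of \cite{MTV} that commuting Hermitian operators with a cyclic vector have simple spectrum. Two things are not done here. We treat only equal parameters, and we count the left cells without identifying them individually.

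\section{The trigonometric Cherednik algebra at $t=0$}

\subsection{Definitions and notation}\label{sec:defns} Let $G$ be a simply connected simple complex group of rank $r$, with maximal torus $T$, roots $R\supset R^+$, highest root $\theta$, Weyl group $W$ and coroot lattice $Y$. Put $\mf{a}=Y\otimes\R\subset\mf{t}=\mathrm{Lie}\,T$, and let $\re:\mf{t}\to\mf{a}$ be the real part. Fix a $W$-invariant inner product on $\mf{a}$, extend it bilinearly to $\mf{t}$, and write $y_q=(q,\cdot)\in\mf{t}^*$.

The group $W_a=Y\rtimes W$ acts on $\mf{a}$ by affine maps, written $w\cdot q$, and $t_\lambda$ is the translation by $\lambda\in Y$. The affine simple roots are $a_0=1-\theta$ and $a_i=\alpha_i$ for $1\le i\le r$. We put $\alpha_0=-\theta$ and $\kappa_i=\frac12(\alpha_i^\vee,\alpha_i^\vee)$, so that $y_{\alpha_i^\vee}=\kappa_i\alpha_i$. The simple reflections are $s_0,\dots,s_r$, and $\mc{A}=\{q: a_i(q)\ge0 \text{ for all } i\}$ is the closed alcove. The group $W_a$ acts on $S=\C[\mf{t}]$ through $W$.

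The \emph{trigonometric Cherednik algebra} $H$, at $t=0$ and with equal parameters, is generated by $\C W_a$ and $S$ subject to
\begin{equation}\label{eq:rel}
y\,s_i-s_i\,s_i(y)=y(\alpha_i^\vee),\qquad y\in\mf{t}^*,\quad 0\le i\le r.
\end{equation}
Multiplication gives an isomorphism of vector spaces $\C W_a\otimes S\to H$.

\subsection{The Calogero-Moser space}\label{sec:centre} The following facts are standard; see \cite{Ob,EOS,Et} and \cite[Theorem 3.1]{EG}. Let $Z$ be the centre of $H$, let $\ee$ be the trivial idempotent of $W$, and put $T^\vee=\Spec\C[Y]$. Then $Z$ contains $\C[Y]^W\otimes S^W$, the algebra $H$ is a finite module over this subring, and $z\mapsto z\ee$ is an isomorphism $Z\to\ee H\ee$. The \emph{Calogero-Moser space} $X=\Spec Z$ thus maps to $T^\vee/W$ and to $\mf{t}/W$. For $\nu\in\mf{t}$, let $H_\nu$ and $Z_\nu$ be the quotients of $H$ and $Z$ by the corresponding maximal ideal of $S^W$, and let $X_\nu=\Spec Z_\nu$.

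Put $\tilde y=y-\frac12\sum_{\alpha>0}y(\alpha^\vee)s_\alpha$. Let $T^\vee_{\rm reg}$ be the open set on which $W$ acts freely. Over $T^\vee_{\rm reg}/W$ the algebra $H$ becomes $\C[T^\vee_{\rm reg}\times\mf{t}]\rtimes W$, and the linear functions on the factor $\mf{t}$ are
\begin{equation}\label{eq:dunkl}
P_y=\tilde y-\frac12\sum_{\alpha>0}y(\alpha^\vee)\,\frac{1+t_{-\alpha^\vee}}{1-t_{-\alpha^\vee}}\,s_\alpha .
\end{equation}

\subsection{Verma modules}\label{sec:verma} Let $J$ be a proper subset of $\{0,\dots,r\}$. Put $\Pi_J=\{\alpha_j:j\in J\}$ and $C_J=\sum_{j\in J}\R_{\ge0}\alpha_j^\vee$. Let $W_J=\langle s_j:j\in J\rangle$, and let $W^J$ be the set of shortest representatives of $W_a/W_J$. The subalgebra $H_J=\C W_J\otimes S$ is a graded affine Hecke algebra. All $H_J$-modules called $V$ are finite dimensional, and their \emph{weights} are the generalized eigenvalues $\mu\in\mf{t}$ of $S$. We call $V$ \emph{tempered} if $\re\mu\in C_J$ for all its weights, and \emph{anti-tempered} if $\re\mu\in-C_J$ for all its weights. If $\Pi_J$ vanishes on $\zeta\in\mf{t}$, then $V\otimes\zeta$ denotes the twist of $V$ by $y\mapsto y+y(\zeta)$. The \emph{Verma module} is
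\[
M(J,V)=H\otimes_{H_J}V=\bigoplus_{w\in W^J}w\otimes V.
\]
It is free over $\C[Y]$, of rank $\dim V\cdot|W|/|W_J|$. If $V$ is simple and has a weight in $W\nu$, then $M(J,V)$ is an $H_\nu$-module.

\subsection{Cycles}\label{sec:cycles} Let $Q=\C(T^\vee)$ and $Q_0=Q^W$. Let $M$ be an $H$-module that is free of finite rank over $\C[Y]$, and put $M_0=Q_0\otimes_{\C[Y]^W}\ee M$. Galois descent gives $Q\otimes_{\C[Y]}M=Q\otimes_{Q_0}M_0$. The composition factors of the $Q_0\otimes_{\C[Y]^W}Z$-module $M_0$ are function fields of irreducible subvarieties $C\subset X$ that are finite and surjective over $T^\vee/W$. Let $m_C(M)$ be the multiplicity of $\C(C)$, and put $\cyc M=\sum_C m_C(M)[C]$. As $M$ is torsion free over $\C[Y]$, its support is the union of those $C$ with $m_C(M)>0$. Moreover
\begin{equation}\label{eq:trace}
\tr_{\C[Y]}(z\,|\,M)=\sum_C m_C(M)\,\mathrm{Tr}_{\C(C)/Q_0}(z),\qquad z\in Z.
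\end{equation}
The field traces on the right are linearly independent, by the Chinese remainder theorem. Hence a linear combination of modules has cycle zero if and only if its trace function vanishes.

\subsection{Tempered modules}\label{sec:KL} Let $\mc{B}$ be the flag variety of $G$. Let $\mc{T}$ be the set of $G$-conjugacy classes of triples $\pi=(x,e,\sigma)$, where
\begin{itemize}
\item $x\in G$ lies in a compact subgroup;
\item $e$ is a nilpotent element of the Lie algebra of $G_x=Z_G(x)$;
\item $\sigma$ is an irreducible representation of $A(x,e)=\pi_0Z_G(x,e)$ occurring in $H^*(\mc{B}^x_e)$.
\end{itemize}
Write $A(e)=A(1,e)$. Complete $e$ to an $\mf{sl}_2$-triple $(e,h,f)$ fixed by $x$, and let $\nu_e\in\mf{a}$ be the dominant conjugate of $h/2$. By Kostant's theorem, $\nu_e$ determines the orbit of $e$.

After conjugation, $x=\exp(2\pi ip)$ for a unique $p\in\mc{A}$. Put $J=\{j:a_j(p)=0\}$. The group $G_x$ is connected, its roots have base $\Pi_J$, and $H_J$ is its graded Hecke algebra. Let $\mc{F}$ be the Springer fibre of $e$ in the flag variety of $G_x$. For $\mu\in\mf{t}$, let $\mc{F}(\mu)\subset\mc{F}$ consist of the Borel subalgebras that contain $h$ and in whose abstract Cartan subalgebra $h/2$ has image $\mu$. We use the following known results. Signs are normalized so that a regular $e$ gives the trivial representation of $W_J$.

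\begin{thm}[\cite{KL,Lcusp,DLP}]
The algebra $H_J$ acts on $H^*(\mc{F})$, commuting with $A(x,e)$ and extending the Springer action of $W_J$. Put $V(\pi)=\Hom_{A(x,e)}(\sigma,H^*(\mc{F}))$.
\begin{enumerate}
\item For fixed $x$, the modules $V(x,e,\sigma)$, with $(e,\sigma)$ taken up to $G_x$-conjugacy, are a complete list without repetition of the simple tempered $H_J$-modules with real weights. The weights of $V(x,e,\sigma)$ lie in $W\nu_e$.
\item The generalized $\mu$-weight space of $H^*(\mc{F})$ is $A(x,e)$-equivariantly isomorphic to $H^*(\mc{F}(\mu))$. The variety $\mc{F}(\mu)$ is smooth and projective and has no odd cohomology.
\item All weights of $V(\pi)$ lie in the interior of $C_J$ in $\mf{a}$ if and only if $G_x$ is semisimple and $e$ is distinguished in its Lie algebra.
\end{enumerate}
\end{thm}

\subsection{The Calogero-Moser partition}\label{sec:partition} By \cite{KL}, the set $\mc{T}$ labels the irreducible tempered representations of the affine Hecke algebra of $W\ltimes X^*(T)$, with real parameter greater than $1$. Note that this extended affine Weyl group is dual to $W_a$. Lusztig \cite[Theorems 4.2, 4.8, 8.1]{Lcells} constructs a bijection $e\mapsto\mathbf{c}_e$ from nilpotent orbits to two-sided cells of $W\ltimes X^*(T)$, such that the cell attached to $(x,e,\sigma)$ is $\mathbf{c}_e$. He also shows that $\mathbf{c}_e$ is finite if and only if $e$ is distinguished. Thus the \emph{Lusztig families} are the sets $\mc{T}_e\subset\mc{T}$ of triples with a given nilpotent orbit.

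For a rational Cherednik algebra, two characters lie in the same block exactly when the supports of their Verma modules meet. We take this as the definition. Write $M(\pi)=M(J,V(\pi))$ and $m_C(\pi)=m_C(M(\pi))$.

\begin{defn}
The \emph{Calogero-Moser partition} of $\mc{T}$ is the partition generated by the relation $\supp M(\pi)\cap\supp M(\pi')\neq\emptyset$.
\end{defn}

\section{The Calogero-Moser flow}

\subsection{}\label{sec:derivation} In the rational case the main tool is the Euler grading. We replace it by a derivation.

\begin{lem}
There is a derivation $\p$ of $H$ with $\p(S)=0$ and $\p(s_i)=a_i(0)(\kappa_i-s_i\,y_{\alpha_i^\vee})$. If $p\in\mc{A}$ is fixed by $W_J$, then $\p=-\ad y_p$ on $H_J$. For $w\in W_a$,
\begin{equation}\label{eq:tri}
\p(w)\in w\,y_{w^{-1}\cdot0}+\sum_{\ell(w')<\ell(w)}w'S .
\end{equation}
\end{lem}

\begin{proof}
By (\ref{eq:rel}) we have $-[y_p,s_i]=-\alpha_i(p)(\kappa_i-s_iy_{\alpha_i^\vee})$. If $a_i(p)=0$, this is the proposed value of $\p(s_i)$. Each defining relation of $H$, the Coxeter relations included, involves only the generators of some $H_J$. On these generators $\p$ agrees with an inner derivation, so it respects the relation. Formula (\ref{eq:tri}) holds for simple reflections. It follows in general by induction on length, because $(ws)^{-1}\cdot0=s(w^{-1}\cdot0)+s\cdot0$.
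\end{proof}

The element $\Omega=\frac12(\cdot,\cdot)\in S^W$ is the Calogero-Moser-Sutherland Hamiltonian. In the deformation of $H$ in which $\alpha_0$ is replaced by $t-\theta$, one computes $\p=-t^{-1}\ad\Omega$ modulo $t$. So $\p$ induces the Hamiltonian vector field of $\Omega$ on $X$. This explains our terminology but is not used in the proofs.

\subsection{Attracting sets}\label{sec:attract} By (\ref{eq:tri}), $\p$ acts locally finitely on $H_\nu$. We grade $H_\nu$ and $Z_\nu$ by the real parts of the generalized eigenvalues of $\p$. Let $X_\nu^+\subset X_\nu$ be the common zero set of the elements of negative degree, let $X_\nu^-$ be that of the elements of positive degree, and put $X_\nu^0=X_\nu^+\cap X_\nu^-$.

The automorphisms $\exp(-s\p)$ define a flow on $X_\nu$. A nonzero exponential polynomial whose exponents have positive real part is not polynomially bounded as $s\to+\infty$. Therefore $X_\nu^+$ is the set of points along whose forward trajectory every regular function grows at most polynomially.

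A \emph{graded module} is a finitely generated $H_\nu$-module with a locally finite operator $\Lambda$ such that $[\Lambda,a]=\p(a)$ for $a\in H$. Degrees are again real parts of generalized eigenvalues. For $q\in\mf{a}$ put $\Lambda_q=\Lambda+y_q$. These operators commute with $S$, and by Lemma \ref{sec:derivation}, $\Lambda_p$ commutes with $H_J$ when $p\in\mc{A}$ is fixed by $W_J$.

\subsection{}\label{sec:graded} Let $V$ be a simple $H_J$-module, and let $p\in\mc{A}$ be fixed by $W_J$. The rule $\Lambda(a\otimes v)=\p(a)\otimes v-a\otimes y_pv$ makes $M(J,V)$ a graded module. By (\ref{eq:tri}), for $w\in W^J$,
\begin{equation}\label{eq:diag}
\Lambda_q(w\otimes v)=w\otimes y_{w^{-1}\cdot q-p}\,v+(\text{terms $w'\otimes v'$ with $\ell(w')<\ell(w)$}).
\end{equation}
If $\mu$ is a weight of $V$ with $\re\mu=\sum_{j\in J}c_j\alpha_j^\vee$, then the corresponding eigenvalue of $\Lambda_q$ has real part
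\begin{equation}\label{eq:degree}
(\re\mu,\,w^{-1}\cdot q-p)=\sum_{j\in J}c_j\kappa_j\,a_j(w^{-1}\cdot q).
\end{equation}
For $q\in\mc{A}$, $w\in W^J$ and $j\in J$ we have $a_j(w^{-1}\cdot q)\ge0$, because $w(a_j)$ is a positive affine root.

\begin{lem}
Let $V$ be a simple $H_J$-module with weights in $W\nu$, and put $M=M(J,V)$.
\begin{enumerate}
\item If $V$ is tempered then $\supp M\subset X_\nu^+$. If $V$ is anti-tempered then $\supp M\subset X_\nu^-$.
\item If $V$ is tempered and $\re\nu\ne0$, then no irreducible component of $\supp M$ lies in $X_\nu^-$.
\end{enumerate}
\end{lem}

\begin{proof}
If $V$ is tempered, then (\ref{eq:degree}) with $q=0$ shows that $M$ lives in degrees $\ge0$. A central element of negative degree is therefore locally nilpotent on $M$. It is nilpotent because $M$ is finite over $Z$. The anti-tempered case is symmetric, and this proves (1).

For (2), suppose that a component lies in $X_\nu^-$, and let $\mf{p}$ be its prime ideal. This is a minimal prime over the $\p$-stable ideal $\mathrm{ann}_ZM$, so it is $\p$-stable. Hence $N=\{m\in M:\mf{p}m=0\}$ is a nonzero $\Lambda$-stable submodule. By (1) the component lies in $X_\nu^0$, so $Z/\mf{p}$ is concentrated in degree $0$. As $N$ is finite over $Z/\mf{p}$, its set of degrees $D$ is finite.

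Let $m\in N$ be nonzero, and let $w$ be of maximal length such that $m$ has a nonzero component in $w\otimes V$. By (\ref{eq:diag}), $D$ contains $(\re\mu,w^{-1}\cdot0-p)$ for some weight $\mu$ of $V$. Apply this to the vectors $t_{n\lambda}m$, where $\lambda\in Y$ is regular and $n\to\infty$. Their components lie in cosets $t_{n\lambda}w'W_J$, with $w'$ in a fixed finite set. If $w\in W^J$ represents such a coset and $j\in J$, then $a_j(w^{-1}\cdot0)=b(-n\lambda)$ for an affine root $b$ from a fixed finite set. This number is non-negative, so it tends to $+\infty$. Every weight $\mu$ of $V$ has $\re\mu\in C_J\setminus\{0\}$. Thus (\ref{eq:degree}) shows that $D$ is unbounded, a contradiction.
\end{proof}

\subsection{}\label{sec:lowest} The next lemma is a converse. It is proved in the manner of the Langlands classification, with the alcove in place of the Weyl chamber.

\begin{lem}
Let $N$ be a nonzero graded module whose support lies in $X_\nu^+$. Then there are $p\in\mc{A}$, with $J=\{j:a_j(p)=0\}$, and a simple tempered $H_J$-submodule $V\subset N$ on which $\Lambda_p$ is a scalar.
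\end{lem}

\begin{proof}
The algebra $Z_\nu$ has finitely many homogeneous generators, and those of negative degree act nilpotently on $N$. Hence only finitely many degrees of $N$ lie below any given bound. A joint eigenvalue $(\mu,d)$ of $S$ and $\Lambda$ on $N$ defines an affine function $F(q)=\re d+(\re\mu,q)$, and $\mu$ lies in the finite set $W\nu$. We may therefore choose such an $F$, and a point $p\in\mc{A}$, so that $F(p)$ is as small as possible.

The operator $\Lambda_p$ has an eigenspace whose eigenvalue has real part $F(p)$. This eigenspace is stable under $H_J$, and the image of $H_J$ in $H_\nu$ is finite dimensional. So it contains a simple $H_J$-submodule $V$. A weight $\mu'$ of $V$ gives the affine function $F(p)+(\re\mu',q-p)$. By minimality, $(\re\mu',q-p)\ge0$ for all $q\in\mc{A}$. The tangent cone of $\mc{A}$ at $p$ is dual to $C_J$, so $\re\mu'\in C_J$.
\end{proof}

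\begin{prop}
For $\nu\in\mf{a}$, the set $X_\nu^+$ is the union of the supports of the $M(x,e,\sigma)$ with $\nu_e\in W\nu$.
\end{prop}

\begin{proof}
These supports lie in $X_\nu^+$ by Lemma \ref{sec:graded}. Conversely, let $N$ be the quotient of $H_\nu$ by the ideal generated by the central elements of negative degree. With $\Lambda=\p$ it is a graded module, and its support is $X_\nu^+$. If $V\subset N$ is as in the lemma, then $HV$ is a $\Lambda$-stable quotient of $M(J,V)$. Now apply the lemma to $N/HV$, and continue. Since $N$ is noetherian, it has a finite filtration by quotients of such Verma modules. The modules $V$ have weights in $W\nu$, so they are of the form $V(x,e,\sigma)$ by Theorem \ref{sec:KL}.
\end{proof}

\section{Cycles and weights}

\subsection{}\label{sec:char} Let $\mc{K}$ be the direct sum, over all $J$, of the complexified Grothendieck groups of finite dimensional $H_J$-modules, modulo the relations $[I,V]=[J,H_J\otimes_{H_I}V]$ for $I\subset J$. Let $\mc{K}_k$ be spanned by the classes $[J,V]$ with $|J|\le k$, and put $\mc{K}_{-1}=0$. By transitivity of induction, $[J,V]\mapsto\cyc M(J,V)$ is a linear map $\cyc$ on $\mc{K}$.

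Define the \emph{character} of $[J,V]$ to be the formal sum of points of $\mf{t}$
\[
\ch[J,V]=\sum_{w\in W,\ w\Pi_J\subset R^+}\ \sum_\mu\,[w\mu],
\]
where $\mu$ runs over the weights of $V$, with multiplicity. Let $R_J^+$ be the positive system with base $\Pi_J$. The weights of $H_J\otimes_{H_I}V$ are the $u\mu$ with $u\in W_J$ and $u\Pi_I\subset R_J^+$. Every $w\in W$ with $w\Pi_I\subset R^+$ is uniquely a product $w'u$ with such a $u$ and with $w'\Pi_J\subset R^+$. So $\ch$ is also well defined on $\mc{K}$.

\subsection{Duality}\label{sec:duality} The following is the graded form of Kato's duality \cite{Ka}. Write $w_J$ and $w_0$ for the longest elements of $W_J$ and $W$.

\begin{lem}
For every $H_J$-module $V$ there is an $H_J$-module $V^\sharp$ whose weights, with multiplicity, are the $w_J\mu$ for $\mu$ a weight of $V$, and such that
\[
[J,V^\sharp]=\sum_{I\subset J}(-1)^{|I|}[I,V|_{H_I}].
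\]
In particular $\ch[J,V^\sharp]=w_0\ch[J,V]$, and $V^\sharp$ is anti-tempered when $V$ is tempered.
\end{lem}

\begin{proof}
The modules $H_J\otimes_{H_I}V$, for $I\subset J$, form a complex under the natural maps with alternating signs. As a vector space $H_J\otimes_{H_I}V=\C[W_J/W_I]\otimes V$, so this is the augmented chain complex of the Coxeter sphere of $W_J$, tensored with $V$. Its only homology is the submodule
\[
V^\sharp=\Big\{\sum_{w\in W_J}(-1)^{\ell(w)}w\otimes w^{-1}v\ :\ v\in V\Big\}\subset H_J\otimes_SV.
\]
This gives the formula in $\mc{K}$. The projection of $V^\sharp$ to the top layer $w_J\otimes V$ of the length filtration is an isomorphism of $S$-modules, which gives the weights. The last sentence follows from $w_J\Pi_J=-\Pi_J$.
\end{proof}

\subsection{}\label{sec:deform} Next we show that a relation between characters can be deformed.

\begin{lem}
Let $\Xi\in\mc{K}_k$ satisfy $\ch\Xi=0$. Then $\Xi$ is a finite sum of elements $\Xi'(1)$, where
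\[
\Xi'(u)=\sum_ib_i\,[J_i,V_i\otimes u\zeta_i],\qquad |J_i|\le k,\quad V_i\text{ simple and tempered},\quad\zeta_i\in\mf{a},
\]
and $\ch\Xi'(u)=0$ for all $u\in\C$.
\end{lem}

\begin{proof}
By the Langlands classification \cite{Ev}, the Grothendieck group of $H_J$ is spanned by the modules induced from $H_I$-modules $V\otimes\zeta$, with $I\subset J$, with $V$ simple and tempered, and with $\zeta\in\mf{a}$ killed by $\Pi_I$. So we can write $\Xi=\sum_ib_i[J_i,V_i\otimes\zeta_i]$ with data as in the statement. Let $\zeta$ be the antidominant conjugate of some $\zeta_i$ of maximal length. Let $\Xi'(u)$ be the sum of the terms $b_i[J_i,V_i\otimes u\zeta_i]$ with $\zeta_i\in W\zeta$.

Suppose that $w\Pi_{J_i}\subset R^+$ and that $\mu$ is a weight of $V_i$. Then $w\re\mu$ is a non-negative combination of positive coroots. Hence
\[
(w\re\mu+w\zeta_i,\,\zeta)\le(w\zeta_i,\zeta)\le(\zeta,\zeta).
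\]
Both inequalities are equalities if and only if $w\zeta_i=\zeta$; for in that case $(w\re\mu,\zeta)=(\re\mu,\zeta_i)=0$. The part of $\ch\Xi$ that lies on the hyperplane $(\re\,\cdot\,,\zeta)=(\zeta,\zeta)$ is therefore the translate by $\zeta$ of
\[
B=\sum_ib_i\sum_{w\Pi_{J_i}\subset R^+,\ w\zeta_i=\zeta}\ \sum_\mu\,[w\mu].
\]
It follows that $B=0$.

The stabilizer $W_\zeta$ is a standard parabolic subgroup of $W$. If $\zeta_i\in W\zeta$, then each $w\in W$ factors uniquely as $vw'$, with $v$ shortest in $vW_\zeta$ and $w'\zeta_i=\zeta$. The roots $w'\Pi_{J_i}$ vanish on $\zeta$, and $v$ preserves the signs of such roots. So $w\Pi_{J_i}\subset R^+$ if and only if $w'\Pi_{J_i}\subset R^+$. Thus $\ch\Xi'(u)$ is the sum over $v$ of the images under $v$ of the translate of $B$ by $u\zeta$, and it vanishes. Now repeat the argument with $\Xi-\Xi'(1)$, which has fewer terms.
\end{proof}

\subsection{}\label{sec:weights} We can now prove the key step.

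\begin{thm}
If $\Xi\in\mc{K}$ and $\ch\Xi=0$, then $\cyc\Xi=0$.
\end{thm}

\begin{proof}
We prove this for $\Xi\in\mc{K}_k$ by induction on $k$. The case $k=-1$ is trivial.

Suppose first that $\Xi=\sum_ib_i[J_i,V_i]$, with $|J_i|\le k$ and each $V_i$ simple and tempered. Both $\ch$ and $\cyc$ decompose according to the $W$-orbit of the weights, so we may assume that all weights lie in one orbit $W\nu$.

If $\re\nu=0$, then no root takes the value $\pm1$ on $W\nu$. The principal series modules of every $H_J$ with weights in $W\nu$ are then irreducible \cite{KR}. Hence each $V_i$ is a principal series module. Taking $J=\{1,\dots,r\}$, we also see that $[\emptyset,w\nu]=[\emptyset,\nu]$ for $w\in W$. So $\Xi$ is a multiple of $[\emptyset,\nu]$, and $\ch\Xi=0$ forces $\Xi=0$.

If $\re\nu\neq0$, put $\Xi^\sharp=\sum_ib_i[J_i,V_i^\sharp]$. By Lemma \ref{sec:duality}, the element $\Xi-(-1)^k\Xi^\sharp$ lies in $\mc{K}_{k-1}$ and has character zero. By induction,
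\[
\cyc\Xi=(-1)^k\cyc\Xi^\sharp.
\]
The composition factors of the $V_i^\sharp$ are anti-tempered. So by Lemma \ref{sec:graded}, every component on the right lies in $X_\nu^-$, and no component on the left does. Hence both sides vanish.

Now let $\Xi\in\mc{K}_k$ be arbitrary, and let $\Xi'(u)$ be as in Lemma \ref{sec:deform}. For purely imaginary $u$ the modules $V_i\otimes u\zeta_i$ are tempered, so $\cyc\Xi'(u)=0$ by the case just treated. For fixed $z\in Z$, the trace (\ref{eq:trace}) of $z$ on $\Xi'(u)$ is a polynomial in $u$. It therefore vanishes at $u=1$, and $\cyc\Xi'(1)=0$ by (\ref{sec:cycles}).
\end{proof}

\section{Nilpotent orbits}

\subsection{The Fourier transform}\label{sec:fourier} Fix a triple $(e,h,f)$, and let $K_e$ be a maximal compact subgroup of its centralizer in $G$. For a subvariety $C$ as in (\ref{sec:cycles}) and commuting elements $x,x'\in K_e$, put
\[
m_C(x,x')=\sum_\sigma\tr\sigma(x')\;m_C(x,e,\sigma).
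\]
When $e$ is distinguished, $K_e=A(e)$ is finite. In that case $\mc{T}_e$ is a subset of Lusztig's set $\mc{M}(A(e))$ of conjugacy classes of pairs $(x,\sigma)$, where $x\in A(e)$ and $\sigma$ is an irreducible representation of its centralizer. The formula above identifies functions on $\mc{M}(A(e))$ with invariant functions of commuting pairs. Lusztig's Fourier transform \cite[Chapter 4]{Lbook} then exchanges $x$ and $x'$, up to inverting them.

\begin{thm}
The number $m_C(x,x')$ depends only on the closed subgroup of $K_e$ generated by $x$ and $x'$. In particular $m_C(x,x')=m_C(x',x)$. If $e$ is distinguished, then the function $(x,\sigma)\mapsto m_C(x,e,\sigma)$, extended by zero to $\mc{M}(A(e))$, is fixed by the non-abelian Fourier transform.
\end{thm}

\begin{proof}
Let $\mc{B}_e(\mu)$ be the variety of Borel subalgebras of $\mathrm{Lie}\,G$ that contain $e$ and $h$, and in whose abstract Cartan subalgebra $h/2$ has image $\mu$. The group $K_e$ acts on it. Let $J$ correspond to $x$ as in (\ref{sec:KL}). The fixed locus $\mc{B}^x$ is a disjoint union of copies of the flag variety of $G_x$, indexed by the $w\in W$ with $w\Pi_J\subset R^+$. On the copy indexed by $w$, the abstract Cartan subalgebras of $G_x$ and $G$ are identified by $w$. Thus $\mc{B}_e(\mu)^x$ is the disjoint union of the $\mc{F}(w^{-1}\mu)$.

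Put $\Xi(x,x')=\sum_\sigma\tr\sigma(x')[J,V(x,e,\sigma)]\in\mc{K}$. Theorem \ref{sec:KL}(2) and the Lefschetz formula give
\[
\ch\Xi(x,x')=\sum_\mu\tr\big(x'\,|\,H^*(\mc{B}_e(\mu)^x)\big)\,[\mu]=\sum_\mu\chi\big(\mc{B}_e(\mu)^{x,x'}\big)\,[\mu],
\]
where $\chi$ is the Euler characteristic. The right hand side depends only on the closed subgroup generated by $x$ and $x'$. By Theorem \ref{sec:weights}, so does $\cyc\Xi(x,x')=\sum_Cm_C(x,x')[C]$.
\end{proof}

\subsection{}\label{sec:special} Put $V_e=V(1,e,1)=H^*(\mc{B}_e)^{A(e)}$ and $M_e=M(1,e,1)$. The $W$-invariants of $V_e$ are spanned by one vector $v_0$, the unit class.

\begin{prop}
The $Z$-module $\ee M_e$ is isomorphic to the coordinate ring of the reduced variety $\supp M_e$. This variety is Cohen-Macaulay and is finite over $T^\vee/W$, of degree $\dim V_e$. It has exactly $\dim V_e$ points over every unitary point of $T^\vee_{\rm reg}$.
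\end{prop}

\begin{proof}
As $V_e$ is simple, $M_e=Hv_0$. Hence $\ee M_e=\ee H\ee\,v_0=Zv_0\cong Z/I$, where $I=\mathrm{ann}_ZM_e$. As a $\C[Y]^W$-module, $Z/I$ is a summand of the free $\C[Y]$-module $M_e$. So it is Cohen-Macaulay and torsion free, of rank $\dim V_e$.

Let $\tau\in T^\vee_{\rm reg}$ be unitary. By (\ref{sec:centre}), the fibre of $Z/I$ at $\tau$ is isomorphic to $V_e$, regarded as a cyclic module over the polynomial ring in the $P_y$. Here $P_y$ acts by (\ref{eq:dunkl}), with $t_\lambda$ replaced by $\tau(\lambda)$. Tempered modules are unitary \cite{BM1}: there is a positive definite Hermitian form on $V_e$ for which $W$ is unitary and $\tilde y$ is skew-Hermitian for real $y$. The coefficients of the reflections in (\ref{eq:dunkl}) are purely imaginary at $\tau$. So for real $y$ the $P_y$ are commuting skew-Hermitian operators, and $V_e$ is semisimple over them. Being also cyclic, it is a sum of $\dim V_e$ distinct characters. Thus $Z/I$ is \'etale over a neighbourhood of the image of $\tau$. Since it is torsion free, it is reduced.
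\end{proof}

\subsection{The main result}\label{sec:main} Write $X_e=X_{\nu_e}^+$, with its reduced structure.

\begin{thm}
Let $G$ be a simply connected simple group.
\begin{enumerate}
\item For $\nu\in\mf{a}$, the attracting set $X_\nu^+$ is non-empty if and only if $\nu\in W\nu_e$ for a nilpotent element $e$. The varieties $X_e$ attached to different orbits are disjoint.
\item We have $X_e=\supp M(1,e,1)$, and $m_C(1,e,1)=1$ for every irreducible component $C$ of $X_e$. For $\pi\in\mc{T}_e$, the support of $M(\pi)$ is a non-empty union of irreducible components of $X_e$.
\item The Calogero-Moser partition of $\mc{T}$ is the partition into Lusztig families. That is, two tempered representations lie in the same Calogero-Moser family if and only if they are attached to the same two-sided cell of $W\ltimes X^*(T)$.
\item The variety $X_e$ is Cohen-Macaulay and is finite over $T^\vee/W$, of degree $\dim H^*(\mc{B}_e)^{A(e)}$.
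\end{enumerate}
\end{thm}

\begin{proof}
Part (1) follows from Proposition \ref{sec:lowest} and the fact that $\nu_e$ determines the orbit of $e$.

Let $\pi=(x,e,\sigma)\in\mc{T}_e$, and let $C$ be a component of $\supp M(\pi)$. After conjugation we may assume that $x\in K_e$. Choose representatives $x_1=x,x_2,\dots,x_n\in K_e$ for the elements of $A(e)$. By orthogonality of characters and Theorem \ref{sec:fourier},
\[
m_C(1,e,1)=\frac1n\sum_{i}m_C(1,x_i)=\frac1n\sum_im_C(x_i,1)=\frac1n\sum_i\sum_{\sigma'}\dim\sigma'\cdot m_C(x_i,e,\sigma').
\]
All the terms on the right are non-negative, and the term indexed by $(x,\sigma)$ is positive. So $C$ is a component of $\supp M_e$. Proposition \ref{sec:lowest} now gives $X_e=\supp M_e$, and Proposition \ref{sec:special} gives the rest of (2), as well as (4).

By (2), each member of $\mc{T}_e$ is linked to $(1,e,1)$. By (1), members of different Lusztig families have disjoint supports. This proves (3).
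\end{proof}

The integer in (4) is the number of left cells in $\mathbf{c}_e$. This was conjectured by Lusztig \cite[comments on {[56]}]{Lcom} and is now known; see \cite[\S5.3]{BH} and \cite[Corollary 11.8]{Based}. So the sheets of $X_e$ and the left cells of $\mathbf{c}_e$ are equal in number, as the finite theory of \cite{BR} would suggest.

\begin{example}
Let $e$ be subregular in $G_2$, so that $A(e)=S_3$. Let $g_2,g_3\in S_3$ have orders $2$ and $3$, and let $\rho$ be the reflection representation. Then $\mc{T}_e$ consists of $(1,1)$, $(1,\rho)$, $(g_2,1)$ and $(g_3,1)$, and their Verma modules have ranks $3,1,3,2$. Theorem \ref{sec:fourier} gives
\[
\cyc M(g_2,1)=\cyc M(1,1),\qquad\cyc M(g_3,1)=\cyc M(1,1)-\cyc M(1,\rho).
\]
One of the three sheets of $X_e$ therefore has multiplicities $(1,1,1,0)$, and the other two have $(1,0,1,1)$. Weighting by the ranks gives $7,8,8$. These are the sizes of the three left cells in $\mathbf{c}_e$.
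\end{example}

\begin{remark}
For simply laced $G$, the operators (\ref{eq:dunkl}) on $H^*(\mc{B}_e)$ are, up to scalar operators, those of quantum multiplication by divisors on the resolved Slodowy slice \cite{BMO}. So $X_e$ is also the spectral variety of the $A(e)$-invariant part of its equivariant quantum cohomology.
\end{remark}

\section{Blocks of finite cells}

\subsection{}\label{sec:blocks} For finite cells the families are blocks, exactly as for the restricted rational Cherednik algebra.

\begin{thm}
The set $X_{\nu_e}^0$ is finite if and only if the cell $\mathbf{c}_e$ is finite. In that case:
\begin{enumerate}
\item $X_{\nu_e}^0$ is a single point $z_e$, and every trajectory in $X_e$ converges to $z_e$;
\item for $\pi\in\mc{T}_e$, the module $M(\pi)$ has a unique maximal $\Lambda$-stable submodule, and the quotient $L(\pi)$ is a simple $H$-module supported at $z_e$;
\item the map $\pi\mapsto L(\pi)$ is a bijection from $\mc{T}_e\subset\mc{M}(A(e))$ to the set of isomorphism classes of simple $H$-modules supported at $z_e$.
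\end{enumerate}
\end{thm}

\begin{proof}
The ring $\C[X_e]$ is non-negatively graded, and $X_{\nu_e}^0$ is the spectrum of its degree zero part. For $M_e$ we have $p=0$ and $\Lambda v_0=0$, so the isomorphism $\C[X_e]\cong\ee M_e$ is graded.

Suppose that $e$ is not distinguished. By Theorem \ref{sec:KL}(3), some weight of $V_e$ has a coefficient $c_j=0$. Infinitely many multiples of the $j$th fundamental coweight have the form $w^{-1}\cdot0$ with $w\in W^J$, where $J=\{1,\dots,r\}$. By (\ref{eq:degree}), the degree zero part of $M_e$ is infinite dimensional. As $M_e$ is finite over $\C[X_e]$, the same is true of $\C[X_e]$, and $X_{\nu_e}^0$ is infinite.

Now let $e$ be distinguished, and let $\pi=(x,e,\sigma)$. The centralizer of $(e,h,f)$ is finite, so $G_x$ is semisimple and $e$ is distinguished in its Lie algebra. Hence $p$ is a vertex of $\mc{A}$, and all the $c_j$ in (\ref{eq:degree}) are positive. For $q\in\mc{A}$ and $w\in W^J$, the number (\ref{eq:degree}) vanishes only if $w^{-1}\cdot q=p$. Since $\mc{A}$ is a fundamental domain, this forces $q=p$ and $w=1$. We conclude:
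\begin{itemize}
\item[$(*)$] for $q\in\mc{A}\setminus\{p\}$, all eigenvalues of $\Lambda_q$ on $M(\pi)$ are positive. Those of $\Lambda_p$ are non-negative, and its generalized kernel is $1\otimes V(\pi)$.
\end{itemize}
Taking $\pi=(1,e,1)$, we see that the degree zero part of $\C[X_e]$ is $\ee V_e=\C v_0$. This proves (1).

Let $\mf{m}\subset Z$ be the ideal of $z_e$. It is $\p$-stable, so $\p$ acts on the finite dimensional algebra $H/\mf{m}H$. A derivation of such an algebra preserves the radical and is inner on the semisimple quotient. Therefore every simple $H/\mf{m}H$-module is a graded module. By Schur's lemma its operator $\Lambda$ is unique up to adding a scalar.

By $(*)$, a proper $\Lambda$-stable submodule of $M(\pi)$ has zero component in the generalized kernel of $\Lambda_p$, because $V(\pi)$ is simple and generates $M(\pi)$. So the sum of all such submodules is proper, and $L(\pi)$ is defined. The support of $M(\pi)$ is a non-empty closed subset of $X_e$ that is stable under the flow, so it contains $z_e$. Thus $M(\pi)/\mf{m}M(\pi)\ne0$. Its head is a semisimple module on which $\Lambda$ is the sum of an element of $H$ and an $H$-linear map. Choosing an eigenvector in a dual multiplicity space gives a simple quotient with $\Lambda$-stable kernel. This quotient must be $L(\pi)$, which proves (2).

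Let $L$ be a simple module supported at $z_e$. By Lemma \ref{sec:lowest} and Theorem \ref{sec:KL}, after adding a scalar to $\Lambda$, it is a graded quotient of some $M(\pi)$ with $\pi\in\mc{T}_e$. So $L\cong L(\pi)$. Finally, by $(*)$, the point $p$ is the unique point of $\mc{A}$ at which the least eigenvalue of $\Lambda_q$ on $L(\pi)$ is minimal, and $V(\pi)$ is the corresponding generalized eigenspace. Neither changes when a scalar is added to $\Lambda$. Hence $L(\pi)$ determines $\pi$.
\end{proof}

\section{Relation to the rational Cherednik algebra}

\subsection{}\label{sec:local} Let $H^{\rm rat}$ be the rational Cherednik algebra of $W$ at $t=0$, with equal parameters. It is generated by $\C[\mf{t}^*]\rtimes W$ and the Dunkl elements
\[
y^{\rm rat}=P_y+\sum_{\alpha>0}\frac{y(\alpha^\vee)}{\alpha^\vee}\,s_\alpha,\qquad\text{which satisfy}\qquad[y^{\rm rat},\lambda]=-\sum_{\alpha>0}y(\alpha^\vee)\alpha(\lambda)\,s_\alpha\quad(\lambda\in\mf{t}).
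\]
Identify the formal neighbourhoods of $1\in T^\vee$ and $0\in\mf{t}^*$ by $t_\lambda=\exp\lambda$. Then (\ref{eq:dunkl}) gives
\begin{equation}\label{eq:compare}
\tilde y-y^{\rm rat}=\sum_{\alpha>0}y(\alpha^\vee)\Big(\frac12\coth\frac{\alpha^\vee}2-\frac1{\alpha^\vee}\Big)s_\alpha .
\end{equation}
The coefficients are power series without constant term. So $H$ and $H^{\rm rat}$ become isomorphic after base change to the completed local ring of $T^\vee/W$ at $1$; compare \cite{Et}. This identifies their simple modules over that point, and it preserves the relation of having the same central character.

\subsection{}\label{sec:rational} Let $G$ be of type $G_2$, $F_4$ or $E_8$. Let $e$ be the distinguished nilpotent element of type $G_2(a_1)$, $F_4(a_3)$ or $E_8(a_7)$, so that $A(e)=S_n$ with $n=3,4,5$ respectively. Let $E$ be the $W$-module $\phi_{1,3}'$, $1_2$ or $168_y$. We need two known facts.
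\begin{itemize}
\item The module $E$ extends to $H^{\rm rat}$, with $\mf{t}$ and all $y^{\rm rat}$ acting by zero \cite[\S3]{Ci}.
\item The module $E$ extends to $H_{\{1,\dots,r\}}$, with all $\tilde y$ acting by zero, and the weights of this extension lie in $W\nu_e$; see the tables in \cite{BM2,CM}.
\end{itemize}
Let $\mc{P}$ be the Calogero-Moser family of $W$ that contains $E$. By \cite[Theorem 1.1]{Ci}, it is Lusztig's cuspidal family in types $G_2$ and $F_4$. In type $E_8$ it contains at least sixteen of the seventeen members of that family. For an irreducible character $\chi$ of $W$, let $L(\chi)$ be the simple head of the baby Verma module of $\chi$ \cite{Go}.

\begin{thm}
Under the identification (\ref{sec:local}), the point of the rational Calogero-Moser space attached to $\mc{P}$ is $z_e$. The rule $L(\chi_\pi)\cong L(\pi)$ defines a bijection $\pi\mapsto\chi_\pi$ from $\mc{T}_e\subset\mc{M}(S_n)$ onto $\mc{P}$. The character $\chi_\pi$ occurs in $\Ind_{W_J}^WV(\pi)$.
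\end{thm}

\begin{proof}
By (\ref{eq:compare}), the $H^{\rm rat}$-module $E$ corresponds to an $H$-module on which $Y$ acts trivially and every $\tilde y$ acts by zero. Its support is therefore a point of $X_{\nu_e}$.

For a positive root $\alpha\neq\theta$ we have $\alpha(\theta^\vee)\in\{0,1\}$. So the vanishing of $[\theta^{\rm rat},\theta^\vee]$ on $E$ reads $\sum_{\alpha>0}\theta(\alpha^\vee)s_\alpha=-2s_\theta$. Since $\tilde\theta=0$ on $E$, the element $\theta\in S$ acts as $-s_\theta$. Also $s_0$ acts as $s_\theta$. Hence $\p(s_0)=\kappa_0(1+s_0\theta)$ acts by zero on $E$, and so does all of $\p(H)$. An element of $Z_{\nu_e}$ of nonzero degree lies in the image of $\p$. Thus $E$ is supported on $X_{\nu_e}^0=\{z_e\}$.

The simple $H^{\rm rat}$-modules with the same central character as $E$ are the $L(\chi)$ with $\chi\in\mc{P}$, by \cite{Go}. The bijection now follows from Theorem \ref{sec:blocks}. For the last statement, take coinvariants for the translation group $Y$ in the surjection $M(\pi)\to L(\chi_\pi)$. The source gives $\Ind_{W_J}^WV(\pi)$, and the target gives $L(\chi_\pi)/\mf{t}L(\chi_\pi)=\chi_\pi$.
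\end{proof}

\begin{thebibliography}{99}

\bibitem{BM1} D.~Barbasch and A.~Moy, Reduction to real infinitesimal character in affine Hecke algebras, \emph{J. Amer. Math. Soc.} 6 (1993).

\bibitem{BM2} D.~Barbasch and A.~Moy, Classification of one $K$-type representations, \emph{Trans. Amer. Math. Soc.} 351 (1999).

\bibitem{Based} \emph{The based rings of affine Weyl groups}, preprint, arXiv:2612.41218.

\bibitem{Be} G.~Bellamy, The Calogero-Moser partition for $G(m,d,n)$, \emph{Nagoya Math. J.} 207 (2012).

\bibitem{BH} P.~Boixeda Alvarez and D.~K.~Hoang, Affine Springer fibers and Slodowy varieties, arXiv:2611.15962.

\bibitem{BR} C.~Bonnaf\'e and R.~Rouquier, Cherednik algebras and Calogero-Moser cells, arXiv:1708.09764.

\bibitem{BT} C.~Bonnaf\'e and U.~Thiel, Computational aspects of Calogero-Moser spaces, arXiv:2112.15495.

\bibitem{BMO} A.~Braverman, D.~Maulik and A.~Okounkov, Quantum cohomology of the Springer resolution, arXiv:1001.0056.

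\bibitem{CD} G.~Chapuy and T.~Douvropoulos, Coxeter factorizations with generalized Jucys-Murphy weights and Matrix Tree theorems for reflection groups, arXiv:2012.04519.

\bibitem{Ci} D.~Ciubotaru, One-$W$-type modules for rational Cherednik algebra and cuspidal two-sided cells, arXiv:1503.07890.

\bibitem{CM} D.~Ciubotaru and A.~Moy, Dirac cohomology of one-$W$-type representations, \emph{Proc. Amer. Math. Soc.} 143 (2015).

\bibitem{DLP} C.~De Concini, G.~Lusztig and C.~Procesi, Homology of the zero-set of a nilpotent vector field on a flag manifold, \emph{J. Amer. Math. Soc.} 1 (1988).

\bibitem{EOS} E.~Emsiz, E.~M.~Opdam and J.~V.~Stokman, Trigonometric Cherednik algebra at critical level and quantum many-body problems, arXiv:0804.0046.

\bibitem{Et} P.~Etingof, Cherednik and Hecke algebras of varieties with a finite group action, \emph{Mosc. Math. J.} 17 (2017).

\bibitem{EG} P.~Etingof and V.~Ginzburg, Symplectic reflection algebras, Calogero-Moser space, and deformed Harish-Chandra homomorphism, \emph{Invent. Math.} 147 (2002).

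\bibitem{Ev} S.~Evens, The Langlands classification for graded Hecke algebras, \emph{Proc. Amer. Math. Soc.} 124 (1996).

\bibitem{Go} I.~Gordon, Baby Verma modules for rational Cherednik algebras, \emph{Bull. London Math. Soc.} 35 (2003).

\bibitem{GM} I.~Gordon and M.~Martino, Calogero-Moser space, restricted rational Cherednik algebras and two-sided cells, \emph{Math. Res. Lett.} 16 (2009).

\bibitem{HO} G.~J.~Heckman and E.~M.~Opdam, Yang's system of particles and Hecke algebras, \emph{Ann. of Math.} 145 (1997).

\bibitem{Ka} S.-I.~Kato, Duality for representations of a Hecke algebra, \emph{Proc. Amer. Math. Soc.} 119 (1993).

\bibitem{KL} D.~Kazhdan and G.~Lusztig, Proof of the Deligne-Langlands conjecture for Hecke algebras, \emph{Invent. Math.} 87 (1987).

\bibitem{KR} C.~Kriloff and A.~Ram, Representations of graded Hecke algebras, \emph{Represent. Theory} 6 (2002).

\bibitem{Lbook} G.~Lusztig, \emph{Characters of reductive groups over a finite field}, Ann. of Math. Studies 107, Princeton, 1984.

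\bibitem{Lcusp} G.~Lusztig, Cuspidal local systems and graded Hecke algebras I, \emph{Publ. Math. IH\'ES} 67 (1988); II, \emph{CMS Conf. Proc.} 16 (1995); III, \emph{Represent. Theory} 6 (2002).

\bibitem{Lcells} G.~Lusztig, Cells in affine Weyl groups IV, \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.} 36 (1989).

\bibitem{Lcom} G.~Lusztig, Comments on my papers, arXiv:1707.09368.

\bibitem{Ma} M.~Martino, The Calogero-Moser partition and Rouquier families for complex reflection groups, \emph{J. Algebra} 323 (2010).

\bibitem{Mi} J.~Michel, Tower equivalence and Lusztig's truncated Fourier transform, arXiv:2207.08462.

\bibitem{MTV} E.~Mukhin, V.~Tarasov and A.~Varchenko, Schubert calculus and representations of the general linear group, \emph{J. Amer. Math. Soc.} 22 (2009).

\bibitem{Ob} A.~Oblomkov, Double affine Hecke algebras and Calogero-Moser spaces, \emph{Represent. Theory} 8 (2004).

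\bibitem{Va} E.~Vasserot, Induced and simple modules of double affine Hecke algebras, \emph{Duke Math. J.} 126 (2005).

\end{thebibliography}

\end{document}
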